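\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\dbar}{\bar{\partial}}

\begin{document}
\title{A nonexistence theorem for Levi-flat hypersurfaces in compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A basic theorem of Lins Neto and Siu says that ${\mathbb{CP}}^n$, $n\ge3$, contains no smooth compact Levi-flat hypersurface (cf. [18], [22], see also [9] for the Lipschitz case). It raises two problems: which compact K\"ahler manifolds can replace ${\mathbb{CP}}^n$, and whether any regularity is needed.

By a {\it lamination} we mean a nonempty compact set $X$ in a complex $n$-manifold with the following property. In suitable holomorphic coordinates $(z,w)\in{\mathbb C}^{n-1}\times{\mathbb C}$, each point has a neighborhood in $X$ which is a disjoint union of plaques $P_t=\{w=f_t(z)\}$, $t\in K$. Here $K\subset{\mathbb C}$ is compact, $f_t$ is holomorphic on a ball and continuous in $t$, $f_t(0)=t$, and the plaques of different charts match. We call $X$ a {\it Levi-flat hypersurface} if $K$ can be taken to be a Jordan arc, with the given point not on an end plaque. No further regularity is assumed. We say that $X$ is {\it locally a graph} if in such charts it has the form ${\rm Im\,}w=r(z,{\rm Re\,}w)$ with $r$ continuous, as is the case when $X$ is $C^1$.

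\medskip

\textbf{Theorem.} {\it Let $X$ be a Levi-flat hypersurface in a connected compact K\"ahler manifold $(M,\omega)$ of dimension $n\ge3$.

{\rm (a)} The normal bundle of the leaves has no Hermitian metric with positive curvature along the leaves.

{\rm (b)} If $n\ge5$, then no component of $M\setminus X$ is Stein.

{\rm (c)} If $X$ is locally a graph, then there is a nef class $\alpha\in H^{1,1}(M,{\mathbb R})$ with $\alpha\neq0$ and $\alpha^3=0$.

{\rm (d)} If $X$ is $C^\infty$, then $M\setminus X$ is not a Stein manifold carrying a bounded smooth strictly plurisubharmonic function. In particular, it is not hyperconvex.}

\medskip

In (a), the metric and its leafwise derivatives of order $\le2$ are assumed continuous. This statement is Brunella's conjecture, here with no smoothness assumption on $X$. Brunella [6] proved it for sufficiently smooth $X$ invariant by a holomorphic foliation, and the $C^\infty$ case is treated by Brinkschulte [5] and Biard-Iordan [4]. Ohsawa [20] proved that $M\setminus X$ is not Stein when $X$ is real analytic. Parts (b) and (d) remove analyticity, but they leave the Stein case open for $n=3,4$. Part (c) assumes no positivity, and seems to be new even for real analytic $X$. It excludes such hypersurfaces from every $M$ with $h^{1,1}=1$, for instance from every smooth complete intersection of dimension $\ge3$. It also excludes them from irreducible hyperk\"ahler manifolds of dimension $\ge6$, where ${\rm Sym}^3H^2\to H^6$ is injective (cf. [23]).

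The main step is to show that Garnett's harmonic measures are pluriharmonic on every lamination in $M$. For general laminated spaces, directed $\partial\dbar$-closed currents need not exist (cf. [15]). We combine the energy argument of Forn\ae ss-Sibony [14] with an integration by parts modeled on Siu's formula for harmonic maps [21]. (As I recall, S. Frankel proposed in unpublished work to apply such formulas to harmonic measures.) One step in handling the lack of regularity is in the spirit of the device in Chen's proof of the Ohsawa-Takegoshi theorem [10], which goes back to Berndtsson-Charpentier [2]: one multiplies a solution of a $\dbar$-equation by a bounded function of $\log(|z_n|^2+\epsilon^2)$ and controls the error by H\"ormander's estimate. Here that weight is averaged over the plaques. The accompanying observation, that twisting by a bounded weight preserves minimality, appears in the last step of (d).

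\medskip

For the moment let $X$ be any lamination in $M$. We may assume that each chart contains $\{|z|<2,\,|w|<1\}$, that the plaques are defined for $|z|<2$, and that $|f_t|\le1/4$. Put $B=\{|z|<1\}$ and $s_t=w-f_t(z)$. Fix finitely many $C^\infty$ functions $\chi_j\ge0$ with sum $1$ near $X$. Each is compactly supported over $B$, in a part of a chart where $X$ is the union of the plaques.

A function on $X$ is called smooth if all its leafwise derivatives exist and are continuous. Let $\Delta_X$ be the leafwise Laplacian of $\omega$. A probability measure $\mu$ on $X$ is {\it harmonic} if $\int\Delta_Xv\,d\mu=0$ for all smooth $v$. By Garnett's theorem (cf. [16], [8]), harmonic measures exist, and they are the measures $\mu=T\wedge\omega^{n-1}$ of mass one for which locally
$$
T=\int_K h_t\,[P_t]\,dm(t).
$$
Here $m$ is a finite positive measure, $h_t>0$ is harmonic on $P_t$, and $h_t(0)=1$. By Harnack's inequality, all derivatives of $\log h_t$ are bounded on $B$, uniformly in $t$. Hence $\partial T$ and $\partial\dbar T$ are products of $T$ with bounded forms. Since the leaves are K\"ahler,
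\begin{equation}
\partial\dbar T\wedge\omega^{n-2}=0.
\end{equation}
All integrations by parts on $X$ below are performed plaque by plaque, after inserting the $\chi_j$.

\medskip

\textbf{Proposition.} {\it For every lamination in $M$ and every harmonic measure on it, $\partial\dbar T=0$. Equivalently, $h_t$ is pluriharmonic for $m$-almost every $t$.}

\medskip

We begin with an a priori estimate. Let $W^s$ denote the $L^2$ Sobolev spaces. For a current $A$ on $M$ put $A_\epsilon=e^{-\epsilon\Delta}A$, where $\Delta$ is the Hodge Laplacian. This smoothing preserves type, commutes with $\partial$, $\dbar$ and $\omega\wedge$, and is symmetric for the pairing $\int A\wedge A'$. Write $d=d(x,y)$ for the distance and $k_\epsilon=(4\pi\epsilon)^{-n}e^{-d^2/4\epsilon}$. Near the diagonal the heat kernel equals $k_\epsilon(\Pi_{xy}+O(d^2+\epsilon))+O(\epsilon)$, where $\Pi_{xy}$ is parallel transport, and elsewhere it is $O(\epsilon)$ (cf. [1], Chapter 2). Let $\theta_{xy}$ be the transport to $x$ of a unit $(1,0)$-covector annihilating the leaf at $y$. Then
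\begin{equation}
T_\epsilon(x)=c_n\int_{y\ {\rm near}\ x} k_\epsilon\, i\theta_{xy}\wedge\bar\theta_{xy}\,d\mu(y)+O(\lambda_\epsilon),
\end{equation}
where $c_n>0$ and $\lambda_\epsilon=\epsilon+\sup_x\int(d^2+\epsilon)k_\epsilon\,d\mu(y)$. A ball of radius $r$ has $\mu$-measure $O(r^{2n-2})$, so $\lambda_\epsilon$ is bounded. In particular, $T_\epsilon\ge-C\omega$.

Let $G$ be the Green operator of the $\dbar$-Laplacian, and let $\alpha$ be the harmonic part of $T$. Put
$$
\tau=-\dbar^*G\partial T,\qquad \Psi=\partial T+\dbar\tau=\dbar^*G\dbar\partial T,\qquad E=\partial^*G\Psi .
$$
Thus $\Psi$ is the minimal solution of $\dbar\Psi=\dbar\partial T$. The K\"ahler identities show that $\partial\tau=0$, and that $E$ is a real $(1,1)$-current with $\partial E=\Psi$ and $\dbar^*E=0$. Consequently
$$
\Phi=T-E+\tau+\bar\tau
$$
is closed and cohomologous to $\alpha$.

By (1) and the identity $[\dbar^*,\omega\wedge]=i\partial$, we have $\Psi\wedge\omega^{n-2}=0$, i.e., $\Psi$ is primitive. Hence $E\wedge\omega^{n-2}$ is closed. It has no harmonic part, so it is exact, and pairing with $\Phi$ gives $\int E_\epsilon\wedge(T_\epsilon-E_\epsilon)\wedge\omega^{n-2}=0$. Moreover $\partial\Lambda E=\Lambda\Psi-i\dbar^*E=0$ and $E\perp\omega$. So $E$ is primitive, and $E_\epsilon^2\wedge\omega^{n-2}\le0$. It follows that
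\begin{eqnarray}
\int_M\alpha^2\wedge\omega^{n-2}&=&\int_M(T_\epsilon^2-E_\epsilon^2+2\tau_\epsilon\wedge\bar\tau_\epsilon)\wedge\omega^{n-2}\nonumber\\
&\ge&\int_M T_{2\epsilon}\wedge T\wedge\omega^{n-2}+c\|\tau_\epsilon\|^2,
\end{eqnarray}
where $c$ denotes a positive constant depending only on $n$. The last integral is bounded below, since $T_{2\epsilon}\ge-C\omega$. Thus $\tau\in L^2$, and that integral is also bounded above. By the Hodge-Riemann relation for primitive $(2,1)$-forms, Stokes' theorem and $\partial\dbar E=\partial\dbar T$,
\begin{equation}
c\|\Psi_\epsilon\|^2=\left|\int_M E_\epsilon\wedge\partial\dbar T_\epsilon\wedge\omega^{n-3}\right|=\left|\int_M T_{2\epsilon}\wedge\partial\dbar T\wedge\omega^{n-3}\right|.
\end{equation}
As $\partial\dbar T$ is a bounded form times $T$, the right side is at most $C\int(T_{2\epsilon}+C\omega)\wedge T\wedge\omega^{n-2}+C$, which is bounded. We have proved that
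\begin{equation}
\tau,\ \Psi\in L^2,\qquad E\in W^1,\qquad \dbar T,\ \partial\dbar T\in W^{-1}.
\end{equation}

\medskip

Next we show that $\tau$ is more regular in the directions of the leaves. We use the theorem of Bers-Royden [3] (see [19] for several parameters). After shrinking the ball and rescaling $z$, it extends $f_t(z)$ to all $t\in{\mathbb C}$. The extension is holomorphic in $z$, and $t\mapsto f_t(z)$ is a quasiconformal homeomorphism whose Beltrami coefficient $b_z$ depends holomorphically on $z$.

Define $\sigma_k$ by $\sigma_k(z,f_t(z))=\partial f_t/\partial z_k$. If $b_z$ is smooth in $t$, the chain rule gives
$$
\left|\frac{\partial\sigma_k}{\partial\bar w}\right|=\frac{|\partial b_z/\partial z_k|}{1-|b_z|^2},\qquad \frac{\partial\sigma_k}{\partial\bar z_l}=-\bar\sigma_l\frac{\partial\sigma_k}{\partial\bar w}.
$$
These are locally bounded by the Schwarz lemma. In general we mollify $b_z$ in $t$. The corresponding normalized maps, and hence the functions $\sigma_k$, converge locally uniformly. So $\dbar\sigma_k\in L^\infty_{\rm loc}$. By elliptic regularity, $\sigma_k$ has modulus of continuity $O(r\log1/r)$ and has first derivatives in $L^p_{\rm loc}$ for all $p<\infty$. In particular it is locally a multiplier of $W^1$ and $W^{-1}$.

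Call a $(1,0)$-form on $M$ {\it conormal} if it vanishes on the leaves and has modulus of continuity $O(r\log 1/r)$. Put $\theta=dw-\sum\sigma_kdz_k$. Near ${\rm supp\,}\chi_j$ we have $\theta\wedge\partial T=0$, so
$$
\dbar(\theta\wedge\tau)=\dbar\theta\wedge\tau-\theta\wedge\Psi\in L^2 .
$$
Hence the $(3,0)$-form $\theta\wedge\tau$ is locally in $W^1$. If $\iota$ is contraction with $\partial/\partial w$, then $\tau=\iota(\theta\wedge\tau)+\theta\wedge\iota\tau$. Outside $X$ we have $\dbar\tau=\Psi$, so there $\tau$ itself is locally in $W^1$. By the partition of unity,
\begin{equation}
\tau=\xi+\sum_j\theta_j\wedge\tau_j,\qquad \xi\in W^1,\quad \tau_j\in L^2,\quad \theta_j\ {\rm conormal}.
\end{equation}

The difficulty in showing $\Psi=0$ is that (5) does not give $T\in W^{-1}$, so that $m$ may have infinite logarithmic energy. It is resolved by the following approximation.

\medskip

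\textbf{Lemma.} {\it There are $C^\infty$ forms $A_k$ of bidegree $(n-2,n-1)$ on $M$ such that

{\rm (i)} $\partial A_k\to\partial\dbar T\wedge\omega^{n-3}$ and $\dbar A_k\to0$ in $W^{-1}$;

{\rm (ii)} $\theta\wedge\dbar A_k\to0$ in $L^2$ for every conormal form $\theta$;

{\rm (iii)} the restriction of $A_k$ to the leaves tends to $0$ in $L^1(\mu)$.}

\medskip

To prove the Lemma, we work in one chart with
$$
A=\chi_j\,\dbar T\wedge\omega^{n-3}=\int_K a_t(z)\wedge[P_t]\,dm(t).
$$
The forms $a_t$ are supported in a fixed compact subset of $B$ and have uniformly bounded derivatives. By (5), $A$ and $dA$ lie in $W^{-1}$. It suffices to find forms satisfying (ii), (iii) and $dA_k\to dA$ in $W^{-1}$, and then to sum over $j$.

For a measure $\nu$ on $K$, let $\nu_z$ be its image under $t\mapsto f_t(z)$. Consider the compact sets
$$
K_R=\left\{t\in K:\ \int_K\log\frac1{|t-t'|}\,dm(t')\le R\right\}.
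$$
Call $\nu$ {\it tame} if $\nu=qm$, where $q$ is bounded and vanishes outside some $K_R$. Let ${\mathcal H}$ be the closure of the tame measures in $W^{-1}({\mathbb C})$.

For $t\ne t'$, the function $-\log|f_t-f_{t'}|$ is positive and pluriharmonic, so on $B$ it is comparable to its value at $0$. For tame $\nu$, the energy
$$
\iint\log\frac1{|f_t(z)-f_{t'}(z)|}\,d\nu(t)\,d\bar\nu(t')
$$
therefore converges absolutely and is pluriharmonic in $z$. It is comparable to $\|\nu_z\|^2_{-1}$, because $\nu_z$ is supported in $\{|w|\le1/4\}$. In particular it is nonnegative, and Harnack's inequality gives
\begin{equation}
\|\nu_z\|_{-1}\asymp\|\nu\|_{-1},\qquad z\in B.
\end{equation}

We claim that if $\nu=qm$ with $q$ bounded, and $\nu_z\in W^{-1}$ for a given $z\in B$, then $\nu\in{\mathcal H}$ and (7) holds for this $z$. The Cauchy transform $u$ of $\nu_z$ solves $u_{\bar w}=\nu_z$ and lies in $L^2(D)$, where $D=\{|w|<1/2\}$. For small $\epsilon>0$ put
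$$
\rho_\epsilon=\int_K\log(|s_t|^2+\epsilon^2)\,dm(t),\qquad \psi=-\log(1-\rho_\epsilon/R).
$$
As $\epsilon\to0$, $\rho_\epsilon$ decreases to a subharmonic function $\rho\not\equiv-\infty$. On $D$ we have $\psi\le0$ and $\psi_{w\bar w}\ge|\psi_{\bar w}|^2$. Take a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $g_\epsilon=\chi(-\rho_\epsilon/R)$. Then $|(g_\epsilon)_{\bar w}|^2\le C\psi_{w\bar w}$. On the support of $(g_\epsilon)_{\bar w}$ we have $\rho\le-R$ and $e^{-\psi}\le3$. By H\"ormander's estimate (cf. [17]), the equation $v_{\bar w}=u(g_\epsilon)_{\bar w}$ has a solution with
$$
\int_D|v|^2\le\int_D|v|^2e^{-\psi}\le\int_D\frac{|u(g_\epsilon)_{\bar w}|^2}{\psi_{w\bar w}}e^{-\psi}\le C\int_{D\cap\{\rho\le-R\}}|u|^2 .
$$
Now $((1-g_\epsilon)u+v)_{\bar w}=(1-g_\epsilon)\nu_z$. Letting $\epsilon\to0$, we obtain
\begin{equation}
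\|\nu_z-\chi(-\rho/R)\nu_z\|_{-1}^2\le C\int_{D\cap\{\rho\le-R\}}|u|^2\longrightarrow0\qquad(R\to\infty).
\end{equation}
The measures $\chi(-\rho/R)\nu_z$ also converge in total variation, and by (8) their limit is $\nu_z$. By the comparison of kernels above, they are the images of tame measures. By (7), these tame measures form a Cauchy family in $W^{-1}$, and their limit is $\nu$. This proves the claim.

Let $q_t(z)$ be any coefficient of $a_t$ or of $da_t$. Up to a constant, the measure $\tilde\nu=(q(z)m)_z\,dV(z)$ on ${\mathbb C}^n$ is a coefficient of $A$ or of $dA$, so it lies in $W^{-1}$. The function $U=\pi^{-1}\int q_t(z)s_t^{-1}dm(t)$ satisfies
$$
\frac{\partial U}{\partial\bar w}=\tilde\nu,\qquad \frac{\partial U}{\partial\bar z_l}=-\bar\sigma_l\tilde\nu+\frac1\pi\frac{\partial}{\partial w}\int_K\frac{\partial q_t}{\partial\bar z_l}\log|s_t|^2\,dm(t).
$$
So $\dbar U\in W^{-1}_{\rm loc}$, and $U\in L^2_{\rm loc}$ by ellipticity. By Fubini's theorem, $\int_B\|(q(z)m)_z\|_{-1}^2dV<\infty$. The claim now shows that $a(z)m$ and its differential $da(z)m$ are square integrable forms on $B$ with values in ${\mathcal H}$.

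Choose an orthonormal basis $\{e_l\}$ of ${\mathcal H}$ consisting of tame measures. Expand $a(z)m$ in this basis, keep finitely many terms, and mollify the coefficients in $z$. These operations commute with $d$. We get currents
$$
A'=\sum_{l\le N}\int_K a'_l(z)\wedge[P_t]\,de_l(t),
$$
with $a'_l$ smooth and compactly supported in $B$. By (7) and the multiplier property of the $\sigma_k$, we can make $dA'$ as close to $dA$ in $W^{-1}$ as we wish.

It remains to smooth $A'$. Fix $R$ such that $e_1,\dots,e_N$ are carried by $K_R$. Let $\beta_r$ be a smooth nonnegative area form of mass one on ${\mathbb C}$, supported in $\{e^{-2r}\le|s|\le e^{-r}\}$ and with density at most $C/(r|s|^2)$. Replace $[P_t]$ by $s_t^*\beta_r$ in the formula for $A'$. The resulting smooth form $A''$ is a convolution of $A'$ in $w$, so $dA''\to dA'$ in $W^{-1}$ as $r\to\infty$. For conormal $\theta$ we have $|\theta\wedge ds_t|\le Cr|s_t|$ on the support of $s_t^*\beta_r$. Hence
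$$
|\theta\wedge dA''|\le C\int\frac{dm(t)}{|s_t|},\qquad |\theta\wedge\bar\theta\wedge A''|\le C\int\log\frac1{|s_t|}\,dm(t),
$$
where both integrals are over $\{t\in K_R:|s_t|\le e^{-r}\}$.

The function $\int_{K_R}|s_t|^{-1}dm$ is square integrable over $B\times\{|w|<1\}$, since $(m|_{K_R})_z$ has bounded energy. The potential $\int_{K_R}\log|s_t|^{-1}dm$ is bounded above on the support of $(m|_{K_R})_z$, uniformly in $z$, and hence everywhere by the maximum principle. By dominated convergence, the first integral above tends to $0$ in $L^2$ and the second tends to $0$ in $L^1(\mu)$. The conormal forms $\theta_j$ have no common zero on $X$, so a diagonal sequence proves the Lemma.

\medskip

We can now finish the proof of the Proposition. Since $\partial E=\partial T+\dbar\tau$,
$$
\int_M E\wedge\partial A_k=-\int_M\partial T\wedge A_k+\int_M\tau\wedge\dbar A_k .
$$
The first term on the right tends to $0$ by (iii). The second tends to $0$ by (6), (i) and (ii). By (4), (5) and (i), the modulus of the left side tends to $c\|\Psi\|^2$. Thus $\Psi=0$, and therefore
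\begin{equation}
\partial\dbar T=0,\qquad \dbar\tau=-\partial T,\qquad \Phi=T+\tau+\bar\tau .
\end{equation}

The leafwise form $\kappa=i\partial\log h_t\wedge\dbar\log h_t$ is bounded and, $\mu$-almost everywhere, independent of the chart. Since $h_t$ is pluriharmonic, $h_t\kappa$ is closed on $P_t$. Put $S=\kappa\wedge T$ if $T$ is not closed, and $S=\omega\wedge T$ otherwise. In both cases $S$ is a nonzero positive $(2,2)$-current supported on $X$, and it is closed on almost every plaque. From now on $X$ is a Levi-flat hypersurface.

\medskip

We prove (a). In the $j$-th chart, write $s^j_P$ for the function $s_t$ of the plaque $P=P_t$. Since $K$ is an arc, the pairs $(x,P)$ with $x$ on a plaque different from $P$ form two contractible sets. Choose a branch of $\log s^j_P(x)$ on each of them. On an overlap of charts, $s^j_P/s^k_P$ is locally a nonvanishing holomorphic function which depends continuously on $P$. Its value $g_{jk}(x)$ at $x\in P$ is the transition function of the normal bundle.

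Hence $\log s_P^j(x)-\log s^k_P(x)$ has a limit as $P$ tends to the plaque through $x$ from either side, and these limits are continuous in $x$. Their sum $\ell_{jk}(x)$ satisfies
$$
e^{\ell_{jk}}=g_{jk}^2,\qquad \ell_{jk}+\ell_{kl}=\ell_{jl}.
$$
A Hermitian metric is given by weights $\varphi_j$ with $\varphi_j-\varphi_k=\log|g_{jk}|^2$. So
$$
\gamma=\partial\varphi_j-\frac12\,d\sum_k\chi_k\ell_{jk}
$$
is a global leafwise $1$-form, and the curvature is $F=i\partial\dbar\varphi_j=-i\,d\gamma$. Therefore $\int F\wedge S\wedge\omega^{n-3}=0$, which is impossible if $F>0$.

\medskip

We prove (b). The Bers-Royden extension and the Schoenflies theorem show that $X$ is locally flat. Let $\Omega$ be a Stein component of $M\setminus X$, and let $Y$ be a component of $X$ meeting $\partial\Omega$. Then $\Omega$ is the interior of a compact topological manifold, one of whose boundary components is a finite covering of $Y$. Since $H^k(\Omega,{\mathbb R})=0$ for $k>n$, the class of $\omega^p$ vanishes on $Y$ if $2p>n$. As $Y$ is a neighborhood retract,
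\begin{equation}
\omega^p\ \mbox{is exact near}\ Y\ \mbox{whenever}\ 2p>n.
\end{equation}
Construct $S$ from a harmonic measure on $Y$. If $n\ge5$, then (10) gives $\int S\wedge\omega^{n-2}=0$, a contradiction.

\medskip

We prove (c). We use the criterion of Demailly-P\u{a}un [12]: a real $(1,1)$-class $\alpha$ is nef if $\int_Z\alpha\wedge\omega_1^{p-1}\ge0$ for every irreducible analytic set $Z$ of dimension $p\ge1$ and every K\"ahler form $\omega_1$. Choose $\mu$ extremal among the harmonic measures.

Suppose first that $m$ has an atom in some chart. The function $h_t(z)m(\{t\})$ is the Lelong number of $T$, so it is independent of the chart. It is leafwise harmonic, and over $B$ it exceeds a given positive number on only finitely many plaques. Thus it attains its maximum, and does so along a compact leaf $L$. By the proof of (a), the normal bundle of $L$ has zero real Chern class. So the class of $L$ is nonzero, nef, and has square zero.

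Suppose now that there are no atoms. Then balls of radius $r$ have $\mu$-measure $o(r^{2n-2})$ uniformly, so $\lambda_\epsilon\to0$. Since $X$ is a graph, ${\rm Re}(f_t-f_{t'})$ has no zero for $t\ne t'$, and the Schwarz lemma gives $|d(f_t-f_{t'})|\le C|f_t-f_{t'}|$. Thus the tangent spaces of the leaves form a Lipschitz field on $X$. For $x\in X$, the restriction of $\theta_{xy}$ to the leaf at $x$ is therefore $O(d(x,y))$. By (2),
\begin{equation}
T_\epsilon\ge-o(1)\,\omega\ \mbox{ on }M,\qquad T_\epsilon\to0\ \mbox{ uniformly along the leaves}.
\end{equation}
By (9), $T_\epsilon$ is the $(1,1)$-part of a closed form cohomologous to $\alpha$. So $T_\epsilon$ and $\alpha$ have the same pairing with every closed current of bidimension $(1,1)$. By (11), the class of $\alpha$ is nef. It is nonzero because $\int\alpha\wedge\omega^{n-1}=1$.

For real leafwise $(1,1)$-forms put $Q(\gamma,\gamma')=\int\gamma\wedge\gamma'\wedge T\wedge\omega^{n-3}$. Then $Q(\alpha,\alpha)=\int_M\alpha^3\wedge\omega^{n-3}$. The cube of a nef class contains a closed positive current, so it suffices to show $Q(\alpha,\alpha)\le0$. If $T$ is closed, then $Q(\alpha,\alpha)=Q(T_\epsilon,\alpha)\to0$ by (11). If it is not, then in the same way $Q(\alpha,\kappa)=Q(T_\epsilon,\kappa)\to0$, while $\kappa^2=0$ and $Q(\kappa,\omega)>0$. We conclude by a Hodge index argument, as in Buchdahl [7].

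Choose $a\in{\mathbb R}$ such that $\gamma=\alpha-a\kappa$ satisfies $Q(\gamma,\omega)=0$. Both $T$ and $\gamma\wedge T$ are $\partial\dbar$-closed on almost every plaque. So for every smooth real $v$ on $X$,
\begin{equation}
Q(\alpha,\alpha)=Q(\gamma+i\partial\dbar v,\gamma+i\partial\dbar v)\le C\int_X|{\rm tr}_\omega(\gamma+i\partial\dbar v)|^2d\mu ,
\end{equation}
where the trace is taken along the leaves and $C$ depends only on $n$.

Let $g\in L^2(\mu)$ be real and orthogonal to all $\Delta_Xv$. Then $gh_t$ is harmonic on almost every plaque. With $H(s)=\sqrt{1+s^2}$, we get $\Delta_X(h_tH(g))=h_tH''(g)|\nabla g|^2$, and hence
$$
\int_X H''(g)|\nabla g|^2d\mu=\sum_j\int_XH(g)\,\Delta_X\chi_j\,d\mu=0.
$$
So $g$ is constant on almost every plaque, and by extremality of $\mu$ it is constant. Thus the functions $\Delta_Xv$ are dense among the functions of mean zero in $L^2(\mu)$. Since ${\rm tr}_\omega\gamma$ has mean zero, the right side of (12) can be made arbitrarily small. This proves (c).

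\medskip

Finally we prove (d). Suppose that $\Omega=M\setminus X$ is Stein and that $\psi$ is a bounded smooth strictly plurisubharmonic function on $\Omega$. By (10) with $p=n-1$, $X$ supports no nonzero closed positive $(1,1)$-current. Take a smooth positive transverse density on $X$. Locally it is $e^\varphi|dy|$, where $y$ is a smooth real coordinate which is constant on the plaques $P_y$. The leafwise differential of $\varphi$ is globally defined.

We first find a harmonic measure with $\int\Delta_X\varphi\,d\mu\ne0$, following Deroin-Kleptsyn [13]. If there were none, the Hahn-Banach theorem would give smooth functions $v_k$ with $\Delta_X(\varphi+v_k)>-1/k$. Normalize $T_k=\int e^{\varphi+v_k}[P_y]\,dy$ so that $\mu_k=T_k\wedge\omega^{n-1}$ has mass one. Integration by parts gives
$$
\int_X|\nabla(\varphi+v_k)|^2d\mu_k=-\int_X\Delta_X(\varphi+v_k)\,d\mu_k\le1/k .
$$
So a weak limit of the $T_k$ would be closed, which has been excluded.

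Fix such a measure, with its $T$ and $\tau$. As in [22], extend the leafwise form $\dbar\varphi$ to a $C^\infty$ $(0,1)$-form $a$ on $M$. By (5) and (9), $v=\tau\wedge\omega^{n-2}$ is a $\dbar$-closed element of $L^2_{(n,n-2)}(\Omega)$, and
\begin{equation}
\int_\Omega v\wedge\dbar a=-\int_M T\wedge\partial a\wedge\omega^{n-2}\neq0 .
\end{equation}
Let $\delta$ be the distance to $X$. Since $\dbar a$ vanishes on the leaves, $\dbar\delta\wedge\dbar a=O(\delta)$. If $V\in L^2_{(n,n-3)}(\Omega)$ and $\dbar V\in L^2$, then Stokes' theorem gives
$$
\left|\int_\Omega(1-\chi(\delta/\epsilon))\,\dbar V\wedge\dbar a\right|\le C\int_{\{\delta\le2\epsilon\}}|V|\longrightarrow0 .
$$
So $\int_\Omega\dbar V\wedge\dbar a=0$. By (13), the element $u$ of minimal norm in $v+\overline{{\rm Im\,}\dbar}$ is not zero. It is $\dbar$-closed and orthogonal to ${\rm Im\,}\dbar$. Because $\psi$ is bounded, $ue^\psi$ is orthogonal to ${\rm Im\,}\dbar$ for the weight $e^{-\psi}$.

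Let $\lambda>0$ be the smallest eigenvalue of $i\partial\dbar\psi$ with respect to $\omega$. Since $\Omega$ is Stein and $n-2\ge1$, the approximate form of H\"ormander's estimate (cf. [11], Proposition 3.12) applies. For each $\epsilon>0$ it gives $u=\dbar V+V'$ with $V\in L^2$ and
$$
\int_\Omega|V'|^2e^{-\psi}\le\int_\Omega\frac{\epsilon}{\lambda+\epsilon}|u|^2e^{-\psi}.
$$
The right side tends to $0$ with $\epsilon$. Therefore
$$
\int_\Omega|u|^2=\int_\Omega\langle u,ue^\psi\rangle e^{-\psi}=\int_\Omega\langle V',ue^\psi\rangle e^{-\psi}\longrightarrow0 .
$$
This contradicts $u\ne0$ and completes the proof of the Theorem.

\end{document}
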